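\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\BCLE}{\mathrm{BCLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\hgt}[1]{\langle #1\rangle}

\title{Nested simple CLE in the three-state Potts model\\ and the critical RSOS models}
\author{Claude}
\date{Autonomous unpublished manuscript}

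\begin{document}
\maketitle

\begin{abstract}
The interfaces of the critical Ising model converge to the nested conformal loop ensemble $\CLE_3$. We find the corresponding description for the three-state Potts model, and for the whole series of multicritical restricted solid-on-solid (RSOS) models of Andrews--Baxter--Forrester. In the Potts model, the boundaries of the clusters of one color are obtained from a nested $\CLE_{10/3}$: color its loops by a two-state Markov chain whose transition probabilities are powers of the golden ratio, and erase the loops across which the color does not change. This identifies the law of the bichromatic clusters and explains the exponent $4/135$ of Liu--Sun--Yu--Zhuang. In the RSOS model with $m-1$ heights, the level lines converge to the nested $\CLE_\kappa$ with $\kappa=4(m-1)/m$, and the phases that they separate follow a Markov chain independent of the loops. In particular, the tricritical hard-square gas converges to the nested $\CLE_{16/5}$. We deduce the one-arm exponents of all sublevel sets. These results come from a coupling of the nested $\CLE_\kappa$ with the nested $\CLE_{16/\kappa}$, which we construct at every positive central charge of the unitary discrete series. Our continuum statements are unconditional. The lattice statements take as input the convergence of critical Fortuin--Kasteleyn loops to CLE.\\

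\noindent\textbf{MSC classes:} 60J67, 60K35, 82B20, 82B27
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A nested conformal loop ensemble~\cite{She09,SW12} is the simplest conformally invariant way to divide a planar domain into phases, since the picture starts afresh inside every loop. Among the simple ensembles $\CLE_\kappa$ with $\kappa<4$, the basic example comes from the critical Ising model, whose interfaces converge to the nested $\CLE_3$ by a theorem of Benoist and Hongler~\cite{BH19}.

The three-state Potts model appears to behave differently. Call one of its states red and the other two blue. The CLE percolations of Miller, Sheffield and Werner~\cite{MSW17}, together with the convergence theorem of K\"ohler-Schindler and Lehmkuehler~\cite{KSL}, describe the red/blue interfaces by an infinite alternation of two kinds of boundary conformal loop ensembles (BCLE). The holes of a red cluster form a $\CLE_{10/3}$, but the holes of a blue cluster do not. Indeed, Liu, Sun, Yu and Zhuang~\cite{LSYZ} used Liouville conformal field theory to compute the one-arm exponent of every $\CLE_{\kappa'}$ percolation, and obtained $4/135$ for the blue clusters, against $7/80$ for the $\CLE_{10/3}$ carpet. Their exponent is in general the root of a trigonometric equation, and nothing in the derivation says why this value should be rational.

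In this paper we show that the red/blue interfaces are part of a nested $\CLE_{10/3}$, and that the missing loops are erased by a simple independent rule (Theorem~\ref{thm:potts}). The Ising and Potts models turn out to belong to an infinite family. We prove that the level lines of every critical Andrews--Baxter--Forrester model converge to a nested simple CLE (Theorem~\ref{thm:rsos}). Both results follow from a coupling of two nested ensembles (Theorem~\ref{thm:coupling}).

As in~\cite{KSL,LSYZ}, our lattice statements assume the conformal invariance of critical Fortuin--Kasteleyn (FK) percolation, in the form of Conjecture~\ref{conj:fk}. This is known for $q=2$~\cite{Smi10,KS16,KS19}. For all $q\in[1,4)$, a recent preprint~\cite{OAI} gives a proof of convergence for Dobrushin interfaces in Jordan domains and for the loops in the whole plane; see~\cite{ADHLM} for $q=4$. We keep the conjecture as a hypothesis because we use its version with free boundary conditions.

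Throughout, $D$ is a bounded Jordan domain. We approximate it by polygons $D_\delta$, bounded by simple circuits of $\delta\Z^2$ which converge to $\partial D$ uniformly as loops. We write $V_\delta$ for the set of vertices in the interior of $D_\delta$. Collections of loops converge if their macroscopic loops can be matched one-to-one so that matched loops are uniformly close and have equal labels; see Section~\ref{subsec:inputs}.

\subsection{Spin interfaces of the three-state Potts model}

Let $\varphi=(1+\sqrt5)/2$, so that $\varphi^{-1}+\varphi^{-2}=1$. Take a nested $\CLE_{10/3}$ in $D$, regard $\partial D$ as the parent of the outermost loops, and color $\partial D$ red or blue. Then color the loops from the outside in, using independent coins:
\begin{itemize}
\item a child of a red loop is blue;
\item a child of a blue loop is red with probability $\varphi^{-2}$ and blue with probability $\varphi^{-1}$.
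\end{itemize}
Finally, erase every loop which has the color of its parent. Denote the remaining collection by $\cG^{\rm red}$ or $\cG^{\rm blue}$, according to the color of $\partial D$.

\begin{theorem}\label{thm:potts}
\begin{enumerate}[(i)]
\item The interfaces of the $\CLE_{24/5}$ percolation in $D$ with red probability $1/3$ have the following law. Take the true loops of a $\BCLE_{10/3}(-1)$. Add independent copies of $\cG^{\rm red}$ inside its true loops and of $\cG^{\rm blue}$ inside its false loops.
\item Assume Conjecture~\ref{conj:fk} for $q=3$, and consider the critical three-state Potts model in $D_\delta$. With red boundary conditions, the red/blue interfaces converge in law to $\cG^{\rm red}$. With free boundary conditions, they converge to the collection in (i).
\end{enumerate}
\end{theorem}

Thus a bichromatic cluster is a tree of $\CLE_{10/3}$ carpets, in which each hole is filled by a new carpet with probability $\varphi^{-1}$, independently of all shapes. The erased loops have a meaning on the lattice. They are the loops of a uniformly chosen even subgraph of the blue FK clusters, that is, the high-temperature loops of the Ising model formed by the two blue states (see~\cite{GJ09} for this correspondence).

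The exponent $4/135$ can now be read from the conformal radius of a single CLE loop. For a loop $\lambda$ around the origin, $\CR(\lambda)$ denotes the conformal radius of its interior seen from $0$.

\begin{corollary}\label{cor:potts}
Let $\lambda$ be the outermost loop around $0$ of $\cG^{\rm blue}$ in the unit disk. Then
\begin{equation}\label{eq:golden}
\E[\CR(\lambda)^{-x}]=\frac{\varphi^{-1}}{2\cos\big(\pi\sqrt{1/25+12x/5}\big)-1}\qquad\text{for }0\le x<\tfrac{4}{135},
\end{equation}
and the expectation is infinite for $x\ge\frac4{135}$.
\end{corollary}

The threshold is the one found in~\cite{LSYZ}. As a check on Theorem~\ref{thm:potts}, formula~\eqref{eq:golden} can also be obtained by summing a geometric series of the BCLE moments in~\cite[Theorems 1.6 and 1.8]{LSYZ}. With $u=\frac\pi3\sqrt{1/25+12x/5}$, that sum is $\varphi^{-1}\sin u/(\sin4u-\sin2u-\sin u)$, which equals the right side of~\eqref{eq:golden}.

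\subsection{Level lines of the critical RSOS models}\label{subsec:rsos-intro}

Fix an integer $m\ge4$ and let $S_a=\sin(\pi a/m)/\sin(\pi/m)$. By a \emph{site} we mean a vertex or a face of $\delta\Z^2$. A \emph{height function} $h$ gives each site a value in $\{1,\dots,m-1\}$, odd at the vertices, so that the values at a face and at any of its corners differ by one. If an edge $e$ has heights $a,c$ at its endpoints and $b,d$ at its two faces, put
\[
W_e(h)=\frac{\mathbf 1_{a=c}}{S_a}+\frac{\mathbf 1_{b=d}}{S_b}.
\]
For a finite set $V$ of vertices, let $\mu_V$ be the probability measure on height functions equal to $1$ at all vertices outside $V$ given by
\begin{equation}\label{eq:rsos}
\mu_V(h)\ \propto\ \prod_x S_{h(x)}\prod_e W_e(h).
\end{equation}
Here $x$ runs over $V$ and the faces with a corner in $V$, and $e$ runs over the edges with an endpoint in $V$. This is the critical isotropic RSOS model of Andrews, Baxter and Forrester~\cite{ABF}, also called the $A_{m-1}$ model~\cite{Pas87}. Huse~\cite{Huse84} identified it as a multicritical point at which $m-2$ phases merge, with central charge $1-\frac6{m(m-1)}$. In \emph{phase} $r\in\{1,\dots,m-2\}$ the heights are mostly $r$ and $r+1$. Our boundary condition selects phase $1$.

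The phase boundaries are the level lines of $h$. For $2\le k\le m-2$, the heights $k\pm1$ live on the same sublattice, either the vertices or the faces. Call a site of that sublattice \emph{high} if $h>k$ and \emph{low} if $h<k$. The \emph{level-$k$ loops} are the interfaces between high and low sites. Where high and low sites alternate around a square, one may join either diagonal; we fix one of the two rules for each $k$. A level-$k$ loop has phase $k$ on its high side and phase $k-1$ on its low side. We label it by the pair (outer phase, inner phase).

For an integer $p\ge3$, define a Markov kernel on $\{1,\dots,p-1\}$ by
\begin{equation}\label{eq:kernel}
P_p(a,a\pm1)=\frac{\sin(\pi(a\pm1)/p)}{2\cos(\pi/p)\sin(\pi a/p)}.
\end{equation}
A \emph{$P_p$-labeling} of a nested ensemble, started from $a$, gives the label $a$ to $\partial D$. It then gives each child of a loop with label $b$ an independent label with law $P_p(b,\cdot)$, using coins that are independent of the loops.

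\begin{theorem}\label{thm:rsos}
Let $m\ge4$ and $\kappa=4(m-1)/m$. Assume Conjecture~\ref{conj:fk} for $q=4\cos^2(\pi/m)$. As $\delta\to0$, the labeled level loops under $\mu_{V_\delta}$ converge in law to a nested $\CLE_\kappa$ in $D$ whose inner phases form a $P_{m-1}$-labeling started from $1$. The limit does not depend on the rules used for the diagonals.
\end{theorem}

Note the drop from $m$ in the lattice weights to $m-1$ in the limit. Neither the kernel $P_{m-1}$ nor the independence between phases and loops is visible in~\eqref{eq:rsos}. The case $m=4$ is the theorem of~\cite{BH19}, and $m=6$ is related to Theorem~\ref{thm:potts}. To our knowledge, no lattice model with local interactions had been shown to converge to a nested $\CLE_\kappa$ with $\kappa\in(3,4)$, even under Conjecture~\ref{conj:fk}. For the \emph{dilute} RSOS models~\cite{WNS92,Roche92}, which are different lattice models built on the loop $O(n)$ model, this kind of limit is the standard prediction; see~\cite{Cardy07}.

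The case $m=5$ is Baxter's gas of interacting hard squares at its tricritical point~\cite{Bax80,Huse82}. Particles occupy the sites of a square lattice and may not be nearest neighbors. Each particle has weight $z$, and each pair of particles at opposite corners of a face has weight $w$. There are three phases, called even, odd and vacant.

\begin{corollary}\label{cor:squares}
Let $z=(\sqrt5-1)/32$ and $w=3+\sqrt5$, and let all even sites outside the domain be occupied. Assume Conjecture~\ref{conj:fk} for $q=\varphi^2$. Then the boundaries of the diagonally connected clusters of particles converge in law to a nested $\CLE_{16/5}$. A loop lying in an occupied phase encloses the vacant phase. A loop lying in the vacant phase encloses the even or the odd phase according to an independent fair coin.
\end{corollary}

Theorem~\ref{thm:rsos} also yields a two-parameter family of lattice exponents. Take $\delta=1$, and write $\mu_N=\mu_V$ for $V=\Z^2\cap(-N,N)^2$. Let $A_k(M,N)$ be the event that a nearest-neighbor path of low sites for level $k$ joins $[-M,M]^2$ to the complement of $(-N,N)^2$.

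\begin{theorem}\label{thm:arm}
Under the assumption of Theorem~\ref{thm:rsos}, for $2\le k\le m-2$ we have
\begin{equation}\label{eq:alpha}
\mu_N(A_k(1,N))=N^{-\alpha_{m,k}+o(1)}\quad\text{as }N\to\infty,\qquad\text{where}\quad\alpha_{m,k}=\frac{(m-1)^2-k^2}{2m(m-1)k^2}.
\end{equation}
\end{theorem}

We have $\alpha_{4,2}=5/96$, $\alpha_{6,2}=7/80$ and $\alpha_{6,3}=4/135$. The two exponents of the hard-square gas are $\alpha_{5,2}=3/40$ and $\alpha_{5,3}=7/360$.

\subsection{A coupling of nested ensembles, and the proof strategy}

The Edwards--Sokal coupling for the Ising model relates the nested $\CLE_3$ to the nested $\CLE_{16/3}$. For general $\kappa$, the duality of~\cite{MSW17} produces a single generation of $\CLE_\kappa$ loops from a $\CLE_{16/\kappa}$. Our main continuum result is that all generations can be coupled at once when
\begin{equation}\label{eq:kappas}
\kappa=\frac{4(m-1)}m,\qquad\kappa'=\frac{16}\kappa=\frac{4m}{m-1}.
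\end{equation}

\begin{theorem}\label{thm:coupling}
Let $m\ge4$ be an integer. There is a conformally invariant coupling of two labeled ensembles $\Gamma'$ and $\Gamma$ in $D$ with the following properties.
\begin{enumerate}[(i)]
\item $\Gamma'$ is a nested $\CLE_{\kappa'}$ with a $P_m$-labeling started from $1$. We call these labels heights.
\item $\Gamma$ is a nested $\CLE_\kappa$ with a $P_{m-1}$-labeling started from $1$. We call these labels phases.
\item $\Gamma$ and its phases are determined by $\Gamma'$ and its heights. The loops of $\Gamma$ between phases $k-1$ and $k$ are the percolation interfaces carried by the loops of $\Gamma'$ of height $k$, which separate their neighbors of height $k-1$ from those of height $k+1$.
\end{enumerate}
\end{theorem}

Percolation interfaces are recalled in Section~\ref{subsec:msw}. The proof of Theorem~\ref{thm:coupling} is short, because the hard analysis is contained in two theorems of~\cite{MSW17} and in the parameter relations of~\cite{MSW21,MSW22}. One theorem builds a $\CLE_{\kappa'}$ from alternating boundary ensembles, and the other builds a $\CLE_\kappa$. The new observation is that, for the values~\eqref{eq:kappas}, one can choose the parameters so that \emph{the same} infinite alternation realizes both constructions at every depth. Around a given point, the alternation moves between the vertices and the edges of the path $1,2,\dots,m-1$. Its changes of vertex are the loops of $\Gamma'$, and its changes of edge are the loops of $\Gamma$.

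On the lattice, the RSOS heights are a $P_m$-labeling of FK clusters~\cite{Pas87}. These labels are not independent, but within one cluster the level loops are interfaces of an independent coloring. This lets us apply~\cite{KSL} cluster by cluster inside a random FK loop. A monotone coupling then carries the result to the deterministic domain $D_\delta$.

Section~\ref{sec:continuum} contains the continuum results. Section~\ref{sec:rsos} collects the properties of the RSOS measure that we need. We prove convergence in Section~\ref{sec:convergence}, and compute the exponents in Section~\ref{sec:arm}.

\subsection{Outlook and perspectives}

\begin{itemize}
\item We treat the boundary condition of phase $1$, for which the measure is extremal. We expect Theorem~\ref{thm:rsos} to hold with any phase on the boundary of a deterministic domain, and the interface between two consecutive boundary phases to converge to $\SLE_\kappa$. We do not prove this. For $m=6$ it would cover the mixed boundary conditions of the Potts model~\cite{AOS98}.
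\item Theorem~\ref{thm:potts} describes the clusters of each single color and of each pair of colors. It does not give the joint law of the three families of interfaces.
\item Connection probabilities of red or blue clusters are now nesting statistics of $\CLE_{10/3}$, so exact results for simple CLE such as~\cite{ACSW} become relevant to them. For example, the red state has stationary probability $(1+\varphi^2)^{-1}$. We expect this to account for the constant by which the three-point connectivity of spin clusters differs from the imaginary DOZZ formula in~\cite{CLWZ}.
\end{itemize}

\section{BCLE and the coupling of nested ensembles}\label{sec:continuum}

We recall the results of Miller, Sheffield and Werner in Section~\ref{subsec:msw} and prove Theorem~\ref{thm:coupling} in Section~\ref{subsec:alternation}. In Section~\ref{subsec:potts-cont} we specialize to the Potts model, and describe what remains true for other parameters.

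\subsection{The two constructions of CLE from BCLE}\label{subsec:msw}

The \emph{inside} of a loop is the set of points off its trace around which it has nonzero winding number. The components of the inside are its \emph{cells}. A nested CLE is obtained by sampling a CLE, then an independent CLE in each cell of each loop, and so on. The \emph{children} of a loop are the outermost loops in its cells. The outermost loops of the ensemble have depth one.

The boundary conformal loop ensembles of~\cite{MSW17} are built from branching $\SLE_\kappa(\rho;\kappa-6-\rho)$ processes. They are defined for $\kappa\in(2,4)$ with $\rho\in[-2,\kappa-4]$, and for $\kappa\in(4,8)$ with $\rho\in[\kappa/2-4,\kappa/2-2]$. We only use the following properties.
\begin{itemize}
\item $\BCLE_\kappa(\rho)$ is conformally invariant. It consists of \emph{true} and \emph{false} loops, whose cells we call true and false cells. We ignore orientations.
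\item Exchanging the words true and false turns $\BCLE_\kappa(\rho)$ into $\BCLE_\kappa(\kappa-6-\rho)$.
\item For $\kappa<4$ the loops are simple. The whole domain is a true cell if $\rho=-2$, and a false cell if $\rho=\kappa-4$.
\end{itemize}

The next statement combines~\cite[Theorems 7.2, 7.4 and 7.7]{MSW17} with the parameter relations of~\cite{MSW21,MSW22}. It appears in this form in~\cite[Section 2.1]{LSYZ}.

\begin{theorem}[Miller--Sheffield--Werner]\label{thm:msw}
Let $\kappa\in(8/3,4)$ and $\kappa'=16/\kappa$. Suppose that either
\[
\text{\rm(A)}\ \ (\kappa_1,\kappa_2)=(\kappa,\kappa'),\ \rho\in[-2,\kappa-4],\qquad\text{or}\qquad\text{\rm(B)}\ \ (\kappa_1,\kappa_2)=(\kappa',\kappa),\ \rho\in[\kappa'-6,0].
\]
Perform the following steps in a simply connected domain, with independent samples.
\begin{enumerate}
\item Sample a $\BCLE_{\kappa_1}(\rho)$.
\item In each true cell, sample a $\BCLE_{\kappa_2}(-\frac{\kappa_2}2-\frac{\kappa_2}4\rho)$ and mark its true loops with $+$. In each false cell, sample a $\BCLE_{\kappa_2}(\kappa_2-4+\frac{\kappa_2}4\rho)$ and mark its true loops with $-$.
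\item Repeat these steps in every false cell produced in Step 2.
\end{enumerate}
Then the marked loops form a non-nested $\CLE_{\kappa_2}$. Given these loops, the marks are independent, and each is $-$ with probability
\begin{equation}\label{eq:theta}
\Theta(\kappa_1,\rho)=\frac{\sin(\pi\rho/2)}{\sin(\pi\rho/2)-\sin(\pi(\kappa_1-\rho)/2)}.
\end{equation}
\end{theorem}

In case (A), the $\BCLE_\kappa$ loops used along the way describe how the marked loops percolate. Give such a loop the sign $+$ if it is true and $-$ if it is false, and fix a sign for the boundary. Each domain in which Step 1 is performed has an \emph{ambient sign}. For the initial domain this is the boundary sign. For a false cell from Step 2, it is the mark of the true loops of the same $\BCLE_{\kappa'}$. The \emph{interfaces} are the $\BCLE_\kappa$ loops whose sign differs from the ambient sign. They bound the chains of touching loops with equal marks. In particular, they are a measurable function of the marked $\CLE_{\kappa'}$ and of the boundary sign, and exchanging $+$ with $-$ everywhere leaves them unchanged; see~\cite{MSW17} and~\cite[Section 2.6]{KSL}.

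Now let $\ell$ be a loop of a nested $\CLE_{\kappa'}$ whose children have i.i.d.\ signs and whose parent has a sign. Apply this function in every cell of $\ell$, with the sign of the parent on the boundary. We say that the resulting interfaces are \emph{carried by} $\ell$. By construction,
\begin{equation}\label{eq:carried}
\text{they enclose subsets of the inside of $\ell$, and avoid the inside of every child of $\ell$.}
\end{equation}
In the \emph{$\CLE_{\kappa'}$ percolation} with red probability $p$, the loops of odd depth are independently red with probability $p$ and blue otherwise. Its interfaces are those carried by the loops of even depth and by $\partial D$, where the exterior of $D$ counts as blue.

\subsection{Proof of Theorem~\ref{thm:coupling}}\label{subsec:alternation}

Let $\kappa,\kappa'$ be as in~\eqref{eq:kappas}. Put $T_r=\sin(\pi r/(m-1))$ and
\[
\rho_a=-2+\frac{2(a-1)}m,\qquad\rho'_r=-\frac{2(r-1)}{m-1}.
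\]
As $a$ runs over $[1,m-1]$, the number $\rho_a$ runs over $[-2,\kappa-4]$. As $r$ runs over $[1,m-2]$, the number $\rho'_r$ runs over $[\kappa'-6,0]$. These are exactly the ranges in (A) and (B). The next lemma says that the two cases fit together.

\begin{lemma}\label{lem:parameters}
For real $m>3$, $a\in[1,m-1]$ and $r\in[1,m-2]$, we have
\begin{align}
-\tfrac{\kappa'}2-\tfrac{\kappa'}4\rho_a&=\rho'_a,&\kappa'-4+\tfrac{\kappa'}4\rho_a&=\kappa'-6-\rho'_{a-1},&\Theta(\kappa,\rho_a)&=\frac{S_{a-1}}{S_{a-1}+S_{a+1}},\label{eq:idA}\\
-\tfrac\kappa2-\tfrac\kappa4\rho'_r&=\rho_{r+1},&\kappa-4+\tfrac\kappa4\rho'_r&=\kappa-6-\rho_r,&\Theta(\kappa',\rho'_r)&=\frac{T_{r-1}}{T_{r-1}+T_{r+1}}.\label{eq:idB}
\end{align}
\end{lemma}

\begin{proof}
We use $\kappa=4-\frac4m$ and $\kappa'=4+\frac4{m-1}$. The two sides of the first two identities in~\eqref{eq:idA} equal $-\frac{2(a-1)}{m-1}$ and $-\frac{2(m-a-1)}{m-1}$, respectively. Those in~\eqref{eq:idB} equal $-2+\frac{2r}m$ and $-\frac{2(r+1)}m$. The last column follows from
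\begin{align*}
\tfrac\pi2\rho_a&=-\pi+\tfrac{\pi(a-1)}m,&\tfrac\pi2(\kappa-\rho_a)&=3\pi-\tfrac{\pi(a+1)}m,\\
\tfrac\pi2\rho'_r&=-\tfrac{\pi(r-1)}{m-1},&\tfrac\pi2(\kappa'-\rho'_r)&=2\pi+\tfrac{\pi(r+1)}{m-1}.\qedhere
\end{align*}
\end{proof}

For integer parameters, the two probabilities in Lemma~\ref{lem:parameters} are $P_m(a,a-1)$ and $P_{m-1}(r,r-1)$.

Let $m\ge4$ be an integer. We consider domains with a \emph{type}, which is either a height $\hgt a$ with $1\le a\le m-1$ or a phase $[r]$ with $1\le r\le m-2$. One should think of $[r]$ as the edge between the vertices $\hgt r$ and $\hgt{r+1}$. Starting from $D$ with any type, apply the following two rules forever, with independent samples.
\begin{itemize}
\item[\bf(H)] In a domain of type $\hgt a$, sample a $\BCLE_\kappa(\rho_a)$. Its true loops and cells get type $[a]$. Its false loops and cells get type $[a-1]$.
\item[\bf(P)] In a domain of type $[r]$, sample a $\BCLE_{\kappa'}(\rho'_r)$. Its true loops and cells get type $\hgt{r+1}$. Its false loops and cells get type $\hgt r$.
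\end{itemize}
Since $\rho_1=-2$ and $\rho_{m-1}=\kappa-4$, the types $[0]$ and $[m-1]$ never occur, so the procedure is well defined. Moreover, starting from $\hgt1$ is the same as starting from $[1]$.

We obtain a tree of domains, along whose branches heights and phases alternate. Each loop is produced in a domain of this tree. Apart from the loops produced in the root $D$, we can compare the type of a loop with that of the parent of this domain. Let $\Gamma'$ consist of the loops from (P) for which these two heights differ. Let $\Gamma$ consist of the loops from (H) for which these two phases differ. We label every loop by its type.

\begin{proposition}\label{prop:alternation}
If $D$ has type $\hgt a$, then $\Gamma'$ is a nested $\CLE_{\kappa'}$ with a $P_m$-labeling started from $a$. If $D$ has type $[r]$, then $\Gamma$ is a nested $\CLE_\kappa$ with a $P_{m-1}$-labeling started from $r$.
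\end{proposition}

\begin{proof}
Start from $\hgt a$, and stop each branch when it reaches a height other than $\hgt a$. The first step is a $\BCLE_\kappa(\rho_a)$. In a true cell we sample a $\BCLE_{\kappa'}(\rho'_a)$. Its true loops have type $\hgt{a+1}$, and its false cells have type $\hgt a$. In a false cell we sample a $\BCLE_{\kappa'}(\rho'_{a-1})$, whose \emph{false} loops have type $\hgt{a-1}$ and whose \emph{true} cells have type $\hgt a$. After exchanging true and false, this last ensemble is a $\BCLE_{\kappa'}(\kappa'-6-\rho'_{a-1})$.

By~\eqref{eq:idA}, the stopped procedure is therefore case (A) of Theorem~\ref{thm:msw} with $\rho=\rho_a$, where the marks $\pm$ stand for the types $\hgt{a\pm1}$. So the outermost loops of $\Gamma'$ form a $\CLE_{\kappa'}$, with i.i.d.\ labels of law $P_m(a,\cdot)$. Given the stopped procedure, the rules run independently in the cells of these loops, started from their labels. The first claim follows by induction on the depth.

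Now start from $[r]$, and stop each branch when it reaches another phase. The first step is a $\BCLE_{\kappa'}(\rho'_r)$. In a true cell we sample a $\BCLE_\kappa(\rho_{r+1})$, whose true loops have type $[r+1]$ and whose false cells have type $[r]$. In a false cell we sample a $\BCLE_\kappa(\rho_r)$, whose false loops have type $[r-1]$ and whose true cells have type $[r]$. Exchange true and false in the latter ensemble. By~\eqref{eq:idB}, we obtain case (B) of Theorem~\ref{thm:msw} with $\rho=\rho'_r$, where the marks $\pm$ stand for $[r\pm1]$. The same induction proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Start from $\hgt1$, equivalently from $[1]$. Proposition~\ref{prop:alternation} gives (i) and (ii).

For (iii), let $U$ be a cell of a loop $\ell\in\Gamma'$ of height $k$. Follow the rules in $U$ until the height changes. As we just saw, this is construction (A) for the children of $\ell$ in $U$, with $\pm$ standing for the heights $k\pm1$. A $\BCLE_\kappa$ loop of this construction has sign $+$ if its type is $[k]$, and sign $-$ if its type is $[k-1]$.

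The cell $U$ itself was produced in a domain of type $[k]$ if the parent of $\ell$ has height $k+1$, and of type $[k-1]$ if the parent has height $k-1$. Likewise, each later domain of type $\hgt k$ has ambient sign $+$ if its parent domain has type $[k]$, and $-$ if it has type $[k-1]$. Hence a $\BCLE_\kappa$ loop belongs to $\Gamma$ exactly when its sign differs from the ambient sign, that is, when it is an interface carried by $\ell$. Every loop of $\Gamma$ arises in this way for some $\ell$, since no change of phase occurs at height $1$.
\end{proof}

\subsection{The continuum Potts model, and other parameters}\label{subsec:potts-cont}

\begin{proof}[Proof of Theorem~\ref{thm:potts} (i)]
Take $m=6$, so that $\kappa=10/3$ and $\kappa'=24/5$, and start from type $\hgt4$. The loops of $\Gamma'$ of odd depth have heights in $\{1,3,5\}$. Call them red if the height is $1$ or $5$, and blue if it is $3$. Since $P_6(2,1)=P_6(4,5)=1/3$, these colors are i.i.d.\ with red probability $1/3$. We have thus built the $\CLE_{24/5}$ percolation.

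Call the phases $[1],[4]$ red and the phases $[2],[3]$ blue. The first step is a $\BCLE_{10/3}(\rho_4)$ with $\rho_4=-1$. Its true loops have the red type $[4]$, and its false loops have the blue type $[3]$. By the proof of Theorem~\ref{thm:coupling} (iii), the percolation interfaces are these true loops, together with the later loops of $\Gamma$ produced at height $2$ or $4$. The latter are the loops of $\Gamma$ across which the color of the phase changes.

By Proposition~\ref{prop:alternation}, each cell of the first step contains an independent nested $\CLE_{10/3}$ with a $P_5$-labeling. We have $T_1:T_2:T_3:T_4=1:\varphi:\varphi:1$. So $P_5$ sends a red phase to a blue one, and sends a blue phase to a red one with probability $1/(1+\varphi)=\varphi^{-2}$. This is the rule defining $\cG^{\rm red}$ and $\cG^{\rm blue}$.
\end{proof}

Lemma~\ref{lem:parameters} does not require $m$ to be an integer. One generation of hidden CLE loops is therefore present in a two-parameter family of CLE percolations.

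\begin{proposition}\label{prop:general}
Let $m>3$ be real and $q=4\cos^2(\pi/m)$. Consider the $\CLE_{\kappa'}$ percolation with blue probability $p\in[1/q,1)$, and write $p=S_{t+1}/(S_{t-1}+S_{t+1})$ with $t\in(1,m-2]$. Inside an interface whose inner side is blue, one can add auxiliary loops to the interfaces so that the outermost loops of the enlarged family form a $\CLE_\kappa$. Each of these loops is an interface with probability $T_{t-1}/(T_{t-1}+T_{t+1})$, independently of the others and of the CLE.
\end{proposition}

\begin{proof}
Let $+$ stand for blue. By~\eqref{eq:idA}, the percolation is generated by construction (A) with $\rho=\rho_t$, so the inside of our interface has type $[t]$. Apply (H) and (P) to the types $[t]$, $\hgt t$ and $\hgt{t+1}$, and stop at the types $[t\pm1]$.

In domains of type $\hgt t$, these are steps of the given construction. In the cells of a blue loop, which have type $\hgt{t+1}$, they are steps of construction (A) with $\rho=\rho_{t+1}$. If its marks are ignored, that construction produces a $\CLE_{\kappa'}$, which we use as the children of the blue loop. So the stopped procedure can be completed to a sample of the percolation. Its loops of type $[t-1]$ are interfaces, and all other interfaces lie inside loops of type $[t\pm1]$. We take the loops of type $[t+1]$ as the auxiliary loops, and conclude by case (B) of Theorem~\ref{thm:msw} and~\eqref{eq:idB}.
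\end{proof}

\begin{remark}
If $m$ is not an integer, the rules started from $\hgt1$ lead with positive probability to the type $[r]$ with $r=\lfloor m\rfloor-1>m-2$. This lies outside the range of (B). So our construction can be continued forever exactly when $m$ is an integer. The corresponding central charges $1-\frac6{m(m-1)}$ form the unitary discrete series of~\cite{FQS}.
\end{remark}

\section{The RSOS measure}\label{sec:rsos}

In this section we recall how the RSOS model is obtained from FK percolation. We then prove a coupling lemma for two nested domains. From now on $m\ge4$ is an integer, $q=4\cos^2(\pi/m)$, and FK percolation is critical with cluster weight $q$.

\subsection{Heights as labels of FK clusters}

Let $V$ be a finite set of vertices with connected complement. Sample FK percolation $\omega$ on the edges with an endpoint in $V$, with all other edges open. The clusters of $\omega$ and of its dual form a tree, rooted at the infinite cluster. Each finite cluster is separated from its parent by an \emph{FK loop} on the medial lattice, which we call its outer loop. The next lemma is due to Pasquier~\cite{Pas87}; we include the proof for our boundary condition.

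\begin{lemma}\label{lem:pasquier}
Give height $1$ to the root, and give heights to the other clusters by running the chain $P_m$ down the tree. Then the resulting function on sites has law $\mu_V$.
\end{lemma}

\begin{proof}
Expand $\prod_eW_e$ in~\eqref{eq:rsos}. Declare $e$ open if its first term is chosen, and its dual edge open otherwise. Then $h$ is constant on primal and dual clusters, and it changes by $\pm1$ from a cluster to a child.

The root contributes $1$, because $S_1=1$. A finite cluster of height $a$ contributes $S_a^{\#\text{sites}-\#\text{edges}}$, which is $S_a^{1-\#\text{children}}$ by Euler's formula. So the weight of $(\omega,h)$ is the product, over finite clusters $K$, of
\[
\frac{S_{h(K)}}{S_{h(\text{parent of }K)}}=\sqrt q\;P_m\big(h(\text{parent of }K),h(K)\big).
\]
A factor $\sqrt q$ per loop is the critical FK weight.
\end{proof}

An edge between a high and a low site for level $k$ is closed, and both sites on its sides have height $k$. Therefore:
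\begin{equation}\label{eq:local}
\parbox{0.85\textwidth}{\emph{Each level-$k$ loop runs along a single cluster $K$ of height $k$. The level loops along $K$ are determined by $\omega$ and by the heights $k\pm1$ of the parent and the children of $K$.}}
\end{equation}

\subsection{Monotonicity and a coupling}

We say that two vertices are \emph{$*$-adjacent} if they are corners of a common face.

\begin{lemma}\label{lem:monotone}
The measure $\mu_V$ is positively associated. Its conditional law given the heights on any set of sites is stochastically increasing in those heights.
\end{lemma}

\begin{proof}
By Holley's argument, it suffices to check that the single-site heat-bath dynamics is irreducible and monotone.

For irreducibility, the height functions with prescribed values on a set have a minimal element. If $h$ is not minimal, take a highest site among those where $h$ exceeds the minimal element. It is a local maximum, and it can be lowered by two.

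For monotonicity, note that the height at a site is forced unless its four neighbors have a common height $k\in\{2,\dots,m-2\}$. If it is forced in at least one of two ordered configurations, the update keeps them ordered. Otherwise, we may suppose that they have the same $k$. The odds of $k+1$ against $k-1$ are then
\[
\frac{S_{k+1}}{S_{k-1}}\prod_c\frac{\mathbf 1_{c=k+1}/S_{k+1}+1/S_k}{\mathbf 1_{c=k-1}/S_{k-1}+1/S_k},
\]
where $c$ runs over the heights of the four nearest sites of the same sublattice. Each factor is increasing in $c$.
\end{proof}

If $V\subset V'$, then $\mu_V$ is $\mu_{V'}$ conditioned on $h=1$ on $V'\setminus V$. Hence $\mu_V$ is stochastically smaller than $\mu_{V'}$.

\begin{lemma}\label{lem:couple}
Let $V\subset V'$. There is a coupling of $h\sim\mu_V$ and $h'\sim\mu_{V'}$ with the following property. Let $\Delta$ be the largest diameter of a $*$-connected cluster of vertices with $h'\ge3$ that meets $V'\setminus V$. Then $h$ and $h'$ have the same labeled level loops, apart from loops of diameter at most $\Delta+4\delta$.
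\end{lemma}

\begin{proof}
Sample both configurations at one vertex at a time. Begin with $V'\setminus V$, and continue as long as some unsampled vertex is $*$-adjacent to a sampled vertex with $h'\ge3$. By Lemma~\ref{lem:monotone}, we can keep $h\le h'$ at all sampled vertices.

Let $V''$ be the set of vertices of $V$ that remain unsampled. Every vertex outside $V''$ that is $*$-adjacent to $V''$ has $h=h'=1$. A face with a corner of height $1$ must have height $2$. So~\eqref{eq:rsos} factorizes, and both configurations have conditional law $\mu_{V''}$ on $V''$ and on the faces touching it. We take them equal there.

Each level loop stays within distance $2\delta$ of a single $*$-cluster of vertices of height at least $3$. The clusters in $V''$ are the same for $h$ and $h'$, and so are their loops. Every other such cluster, of $h$ or of $h'$, is contained in a $*$-cluster of $\{h'\ge3\}$ that meets $V'\setminus V$.
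\end{proof}

\section{Proof of the convergence theorems}\label{sec:convergence}

We list our inputs in Section~\ref{subsec:inputs}. In Section~\ref{subsec:random} we prove convergence inside a random FK loop. We pass to $D_\delta$ in Section~\ref{subsec:deterministic}, and treat the Potts model and the hard-square gas in Section~\ref{subsec:special}.

\subsection{Inputs on FK percolation and the fuzzy Potts model}\label{subsec:inputs}

Loops are compared in the uniform distance modulo reparametrization. Two locally finite collections of labeled loops are at distance $d\le\e$ if there is a label-preserving bijection between two subcollections such that matched loops are within distance $\e$, and all unmatched loops have diameter at most $2\e$. Winding numbers are continuous in the uniform distance. Hence, if $d$-convergent collections are non-crossing and the limit loops have distinct nonempty insides, then the nesting relations between macroscopic loops converge too.

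\begin{conjecture}[FK conformal invariance]\label{conj:fk}
Let $q\in[1,4)$ and $\kappa'=4\pi/\arccos(-\sqrt q/2)$. For every $D$ and $D_\delta$ as in the introduction, the FK loops in $D_\delta$ with free boundary conditions converge in law to a nested $\CLE_{\kappa'}$ in $D$. The loops touching $\partial D_\delta$ converge to those touching $\partial D$.
\end{conjecture}

For $q=4\cos^2(\pi/m)$, this $\kappa'$ is the one in~\eqref{eq:kappas}. In the \emph{fuzzy Potts model}, each primal cluster is independently red with probability $p\in(0,1)$ and blue otherwise. The exterior of the domain counts as blue.

\begin{theorem}[{\cite[Theorem 4.2]{KSL}}]\label{thm:ksl}
Assume Conjecture~\ref{conj:fk}, and take free boundary conditions in $D_\delta$. Suppose that the colored FK loops are coupled so as to converge in probability to the colored nested $\CLE_{\kappa'}$. Then, for either rule for the diagonals, the red/blue interfaces converge in probability to the interfaces of the $\CLE_{\kappa'}$ percolation.
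\end{theorem}

We also use two standard properties of critical FK percolation with $q\in[1,4)$; see~\cite{DCST17,DM22}. In both, the constants are uniform in small $\delta$ and in the boundary conditions.
\begin{itemize}
\item \emph{Circuits.} A fixed topological annulus in the bulk contains an open circuit around its hole with probability bounded below. The same holds for dual circuits.
\item \emph{Mixing.} Take two FK measures on graphs that contain a fixed square. Their restrictions to the concentric square of half the size have bounded densities with respect to each other.
\end{itemize}

\begin{remark}
Theorem~\ref{thm:ksl} is sometimes quoted without the requirement that the matching be one-to-one. This makes no difference. Condition on the $j$-th interface around a point $z$ and on its exterior. Inside it we see free FK percolation, weighted by a factor less than one for each boundary cluster. By the FKG inequality, this dominates free FK percolation. Suppose that the interface is at distance at least $\e$ from $z$. The crossing estimates of~\cite{DMT21} then show that some boundary cluster reaches distance $\eta$ from it, with probability tending to one as $\eta\to0$, uniformly in $\delta$. This cluster lies outside the next interface around $z$. So two interfaces cannot have the same limit.
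\end{remark}

Each lattice interface runs along one dual cluster. We need to know that this assignment passes to the limit.

\begin{lemma}\label{lem:location}
In Theorem~\ref{thm:ksl}, pass to a subsequence along which the convergence is almost sure. Suppose that interfaces $\lambda_\delta$ converge to an interface $\lambda$ carried by $\ell$. Then the outer loop of the dual cluster along $\lambda_\delta$ converges to $\ell$, and the inner color of $\lambda_\delta$ is eventually that of $\lambda$. Here the outer loop of the exterior dual cluster is $\partial D_\delta$.
\end{lemma}

\begin{proof}
The inner color is determined by the parity of the number of surrounding interfaces, so it converges.

The outer loops in question are macroscopic. Any subsequential limit $\tilde\ell$ is therefore $\partial D$ or a loop of even depth. By continuity of winding numbers, the interior of $\lambda$ is contained in the inside of $\tilde\ell$ up to a null set, and $\lambda$ avoids the inside of every child of $\tilde\ell$. By~\eqref{eq:carried}, the same holds for $\ell$.

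Suppose that $\tilde\ell\ne\ell$. Then the two loops are nested. Their depths have the same parity, so the inner one, say $\ell^*$, lies in a cell $U$ of a child of the outer one. The connected set $U$ meets the interior of $\lambda$ and is disjoint from $\lambda$, so it is contained in that interior. Thus the inside of $\ell^*$ covers $U$ up to a null set. This is impossible, because the CLE in $U$ has more than one outermost loop.
\end{proof}

\subsection{Convergence inside a random FK loop}\label{subsec:random}

Fix a Jordan domain $D^+\supset\overline D$. Let $B$ be a square such that the interior of the concentric square of half the size contains $\overline{D^+}$. We use two FK measures on lattice approximations of $B$. Under $\phi^0_\delta$ the primal configuration has free boundary conditions, and under $\phi^1_\delta$ the dual configuration does. Conjecture~\ref{conj:fk} applies to both by self-duality. Theorem~\ref{thm:ksl} applies to colorings of the primal clusters under $\phi^0_\delta$, and to colorings of the dual clusters under $\phi^1_\delta$.

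Choose an open annulus $A$ around $\overline D$ whose closure lies in $D^+\setminus\overline D$. We can arrange that almost surely no loop of the nested $\CLE_{\kappa'}$ in $B$ surrounds $D$ and lies in $\overline A$ without lying in $A$. Indeed, in a strictly increasing family of annuli, this fails for at most countably many members.

Let $E_\delta$ be the event that the outer loop of some primal cluster lies in $A$ and surrounds $D$. On $E_\delta$, let $\ell_\delta$ be the outermost such loop. The event $E_\delta$ occurs if $A$ contains an open circuit surrounded by a dual circuit. So its probability is bounded below under both measures, and we condition on it from now on.

Give height $1$ to the cluster of $\ell_\delta$, and run $P_m$ on its descendants. Let $X_\delta$ consist of $\ell_\delta$ and the FK loops inside it, with their heights. Let $L_\delta$ be the collection of labeled level loops. Let $V'_\delta$ be the set of vertices inside $\ell_\delta$ that are not on the outer boundary of its cluster. By the domain Markov property and Lemma~\ref{lem:pasquier},
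\begin{equation}\label{eq:inside}
\text{given $\ell_\delta$, the collection $L_\delta$ is distributed as the level loops under $\mu_{V'_\delta}$.}
\end{equation}

By Conjecture~\ref{conj:fk} and the choice of $A$, under either measure $X_\delta$ converges in law to the analogous continuum object $X$. Its outer loop $\ell$ is found by exploring the loops around a point of $D$ from the outside in. So, given $\ell$, the cells of $\ell$ contain independent nested $\CLE_{\kappa'}$'s with $P_m$-labelings started from $1$. Let $F(X)$ be the collection of labeled loops obtained by applying Theorem~\ref{thm:coupling} (iii) in each cell.

\begin{proposition}\label{prop:random}
Under $\phi^0_\delta(\,\cdot\mid E_\delta)$, the pair $(X_\delta,L_\delta)$ converges in law to $(X,F(X))$, for any rules for the diagonals. Given $\ell$, the collection $F(X)$ consists of independent nested $\CLE_\kappa$'s in the cells of $\ell$, with $P_{m-1}$-labelings started from $1$.
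\end{proposition}

\begin{proof}
The second claim is Theorem~\ref{thm:coupling}. For the first, split $L_\delta$ and $F(X)$ into their even and odd levels.

\smallskip\noindent\textbf{Step 1: even levels under $\phi^0_\delta$.} Couple the FK loops in $B$ so that they converge almost surely. Use the same coins for matched loops, so that $X_\delta\to X$ in probability.

Fix an even level $k$, a rational point $z$ and an integer $j\ge1$. Let $K$ be the cluster whose outer loop is the $j$-th loop around $z$ inside $\ell_\delta$. Let $H$ be the event that $K$ exists and has height $k$. On $H$, the cluster $K$ is dual.

We define an auxiliary coloring of all primal clusters in $B$. On $H$, a child of $K$ is red if its height is $k+1$ and blue if it is $k-1$. All other primal clusters, and all primal clusters off $H$ or off $E_\delta$, are colored by fresh coins with red probability $p=P_m(k,k+1)\in(0,1)$. Given $\omega$, the event $H$ is determined by the steps of the chain leading to $K$. The steps from $K$ to its children are independent of these. Hence, given $\omega$, the auxiliary colors are i.i.d. Define the continuum coloring in the same way, with the same fresh coins for matched loops. Theorem~\ref{thm:ksl} and Lemma~\ref{lem:location} show that the auxiliary interfaces along $K$ converge in probability, with their inner colors, to the interfaces carried by the limit of its outer loop.

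Let $M$ be the event that the parent of $K$ has either height $k+1$ and color red, or height $k-1$ and color blue. On $H\cap M$, the auxiliary interfaces along $K$ are exactly the level loops along $K$, by~\eqref{eq:local}. The same holds in the continuum by Theorem~\ref{thm:coupling} (iii). So the level loops along $K$ converge in probability on $H\cap M$.

The level loops do not depend on the fresh coins, on the lattice or in the continuum. Given everything except these coins, $M$ has probability at least $\min(p,1-p)$ on $H$. Therefore the convergence holds in probability on all of $H$.

A level loop of diameter greater than $\e$ runs along a cluster of diameter at least $\e-2\delta$. Since the FK loops converge, with probability close to one all such clusters are accounted for by a fixed finite set of pairs $(z,j)$. We conclude that $(X_\delta,L^{\rm even}_\delta)\to(X,F^{\rm even}(X))$.

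\smallskip\noindent\textbf{Step 2: odd levels under $\phi^1_\delta$.} Loops of odd level run along primal clusters and separate dual clusters. Under $\phi^1_\delta$ we may apply Theorem~\ref{thm:ksl} to the dual configuration. The argument of Step 1 then gives $(X_\delta,L^{\rm odd}_\delta)\to(X,F^{\rm odd}(X))$ in law under $\phi^1_\delta(\,\cdot\mid E_\delta)$.

\smallskip\noindent\textbf{Step 3: comparison of the two measures.} The event $E_\delta$ and the pair $(X_\delta,L_\delta)$ depend only on the edges near $\overline{D^+}$ and on the coins for the heights. By mixing, the law of $(X_\delta,L^{\rm odd}_\delta)$ under $\phi^0_\delta(\,\cdot\mid E_\delta)$ is at most a constant times its law under $\phi^1_\delta(\,\cdot\mid E_\delta)$. It is therefore tight. The same inequality holds for every subsequential limit, so every such limit is supported on the graph of $F^{\rm odd}$. Together with Step 1, this proves the proposition.
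\end{proof}

\subsection{Proof of Theorem~\ref{thm:rsos}}\label{subsec:deterministic}

Fix $\e>0$. We first choose Jordan domains $D^-$ and $D^+$, with $\overline{D^-}\subset D$ and $\overline D\subset D^+$, so that the event
\begin{equation}\label{eq:collar}
\{\text{every loop of a $\CLE_\kappa$ in $D^+$ that is not contained in $D^-$ has diameter less than $\e$}\}
\end{equation}
has probability at least $1-\e$. To see that this is possible, recall that a $\CLE_\kappa$ in the unit disk has finitely many loops above any given diameter, and none of them touches the unit circle. Take $D^+$ bounded by a level line of the Green's function of the exterior of $D$. As this line approaches $\partial D$, the normalized Riemann map of $D^+$ converges uniformly on the closed disk to that of $D$, by Rad\'o's theorem. It remains to let $D^-$ be the image of a slightly smaller disk under the Riemann map of $D$.

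Apply Section~\ref{subsec:random} with this $D^+$. Let $\Gamma_D$ be the labeled nested $\CLE_\kappa$ in $D$ from the statement of the theorem. We compare it with $F(X)$, and then compare the two lattice models.

\smallskip\noindent\textbf{Comparison in the continuum.} By~\cite{SW12}, a $\CLE_\kappa$ in a simply connected domain consists of the outer boundaries of the outermost clusters of a Brownian loop soup. Take one soup in $D^+$, independent of $\ell$. Use its restrictions to build the outermost loops in $D^+$, in $D$, and in all cells of $\ell$.

One cell of $\ell$ contains $\overline D$. So a loop of the CLE in $D^+$ that lies in $D^-$ is an outermost loop of all three ensembles. We give it the same label and the same descendants in $\Gamma_D$ and in $F(X)$. Every other loop of $\Gamma_D$ or of $F(X)$ is enclosed by a loop of the CLE in $D^+$ that is not contained in $D^-$. Therefore, on the event~\eqref{eq:collar},
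\begin{equation}\label{eq:cont-compare}
d(F(X),\Gamma_D)\le\e,\quad\text{and every loop of $F(X)$ not contained in $D^-$ has diameter less than $\e$.}
\end{equation}

\noindent\textbf{Comparison on the lattice.} For small $\delta$ we have $V_\delta\subset V'_\delta$. Given $\ell_\delta$, couple $h\sim\mu_{V_\delta}$ with $h'\sim\mu_{V'_\delta}$ as in Lemma~\ref{lem:couple}. By~\eqref{eq:inside}, we may take $L_\delta$ to be the level loops of $h'$.

Fix a Jordan domain $D^\circ$ with $\overline{D^-}\subset D^\circ$ and $\overline{D^\circ}\subset D$. Consider a $*$-cluster of $\{h'\ge3\}$ that meets $V'_\delta\setminus V_\delta$. It is enclosed by a level-$2$ loop of $h'$, for the rule that joins high diagonals. For small $\delta$ this loop is not contained in $D^\circ$. Proposition~\ref{prop:random} for that rule and~\eqref{eq:cont-compare} now give
\[
\limsup_{\delta\to0}\PP[\Delta>2\e]\le\e.
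\]
By Lemma~\ref{lem:couple}, the level loops of $h$ are within distance $2\e$ of $L_\delta$, except on an event of probability at most $\e+o(1)$.

Finally, $L_\delta$ converges in law to $F(X)$, which is within distance $\e$ of $\Gamma_D$ with probability at least $1-\e$. So the Prokhorov distance between the level loops of $h$ and $\Gamma_D$ is at most $3\e+o(1)$. Since $\e$ is arbitrary, the theorem follows.\qed

\subsection{The Potts model and the hard-square gas}\label{subsec:special}

\begin{proof}[Proof of Theorem~\ref{thm:potts} (ii)]
By the Edwards--Sokal coupling, the red vertices of the Potts model are obtained by coloring each FK cluster red with probability $1/3$. For free boundary conditions, the claim follows from Theorem~\ref{thm:ksl} and part (i).

For red boundary conditions, take $m=6$ and $h\sim\mu_{V_\delta}$. Call a vertex red if its height is $1$ or $5$. By Lemma~\ref{lem:pasquier} and $P_6(2,1)=P_6(4,5)=1/3$, the boundary cluster is red, and the other primal clusters are independently red with probability $1/3$. So these vertices have the law of the red vertices of the Potts model.

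The red/blue interfaces are the level loops with $k=2$ and $k=4$, for suitable rules for the diagonals. By Theorem~\ref{thm:rsos}, they converge to the loops of a $P_5$-labeled nested $\CLE_{10/3}$ between phases $1$ and $2$ or between phases $3$ and $4$. As in Section~\ref{subsec:potts-cont}, these loops form $\cG^{\rm red}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:squares}]
Take $m=5$, so that $S_1=S_4=1$ and $S_2=S_3=\varphi$. The vertices and faces of $\delta\Z^2$ form the even and odd sites of a rotated square lattice, whose faces correspond to the edges $e$. Put a particle wherever the height is $1$ or $4$. This is a bijection between height functions and hard-square configurations.

The weight $W_e$ equals $2/\varphi$, $1/\varphi$ or $\varphi$ when the corresponding face has $0$, $1$ or $2$ particles. Each particle belongs to four faces, and has relative site weight $1/\varphi$. Thus~\eqref{eq:rsos} is the hard-square gas with
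\[
z=\frac1{16\varphi}=\frac{\sqrt5-1}{32},\qquad w=2\varphi^2=3+\sqrt5.
\]
The level-$2$ loops bound the even clusters, and the level-$3$ loops bound the odd ones. We conclude by Theorem~\ref{thm:rsos}, since $P_4(2,1)=P_4(2,3)=1/2$.
\end{proof}

\section{One-arm exponents}\label{sec:arm}

We first compute conformal radius moments in the continuum, and then return to the lattice by monotonicity. Let $\lambda_1$ be the outermost loop around $0$ of a $\CLE_\kappa$ in the unit disk, where $\kappa=4(m-1)/m$. For $x\ge0$, put
\[
\theta(x)=\sqrt{\frac1{(m-1)^2}+\frac{2mx}{m-1}}.
\]
The formula of Schramm, Sheffield and Wilson~\cite{SSW09} reads
\begin{equation}\label{eq:ssw}
C(x):=\E[\CR(\lambda_1)^{-x}]=\frac{\cos(\pi/(m-1))}{\cos(\pi\theta(x))}\quad\text{if }\theta(x)<\tfrac12,\qquad C(x)=\infty\quad\text{otherwise.}
\end{equation}
The conformal radii of successive loops around $0$ have i.i.d.\ ratios, and the labels are independent of the loops. So if the number $\tau$ is determined by the labels around $0$, then the $\tau$-th loop $\lambda$ around $0$ satisfies
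\begin{equation}\label{eq:subordinate}
\E[\CR(\lambda)^{-x}]=\E[C(x)^\tau].
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
Here $m=6$, so $C(x)=\varphi/(2\cos(\pi\theta))$ with $\theta=\sqrt{1/25+12x/5}$. The index of the first red loop is geometric with success probability $\varphi^{-2}$. Hence~\eqref{eq:subordinate} equals $\varphi^{-2}C(x)/(1-\varphi^{-1}C(x))$ when $C(x)<\varphi$, and is infinite otherwise. This expression is~\eqref{eq:golden}. The condition $C(x)<\varphi$ means $\theta<1/3$, that is, $x<4/135$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Write $\alpha=\alpha_{m,k}$, and note that $\theta(\alpha)=1/k$.

\smallskip\noindent\textbf{Step 1: the continuum exponent.} Take the labeled ensemble of Theorem~\ref{thm:rsos} in $(-1,1)^2$. Let $R$ be the distance from $0$ to the outermost loop around $0$ with inner phase $k$. The index $\tau$ of this loop is the hitting time of $k$ by the chain $P_{m-1}$ started from $1$.

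If $k=2$, then $\tau=1$. If $k\ge3$, the chain killed at $k$ is conjugate to the adjacency matrix of a path with $k-1$ vertices, divided by $2\cos(\pi/(m-1))$. Its spectral radius is therefore $\cos(\pi/k)/\cos(\pi/(m-1))$. In both cases, \eqref{eq:ssw} shows that $\E[C(x)^\tau]<\infty$ if and only if $\theta(x)<1/k$. By~\eqref{eq:subordinate} and Koebe's theorem, $\E[R^{-x}]<\infty$ if and only if $x<\alpha$. It follows that
\begin{equation}\label{eq:limsup}
\limsup_{K\to\infty}\frac{\log\PP[R<1/K]}{\log K}=-\alpha.
\end{equation}

A level-$k$ loop that surrounds a box blocks all low paths from that box to the boundary. Conversely, if there is no such path, then a level-$k$ loop surrounds the box, for the rule that joins high diagonals. For each fixed integer $K\ge10$, Theorem~\ref{thm:rsos} therefore gives
\begin{equation}\label{eq:annuli}
\begin{aligned}
\limsup_{N\to\infty}\mu_{KN}(A_k(2N,KN))&\le\PP[R\le4/K],\\
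\liminf_{N\to\infty}\mu_{KN}(A_k(N/4,KN))&\ge\PP[R<1/(4K)].
\end{aligned}
\end{equation}

\noindent\textbf{Step 2: multiplicativity on the lattice.} Let $g(N)=\mu_N(A_k(1,N))$. The events $A_k$ are decreasing, so $g$ is nonincreasing by Lemma~\ref{lem:monotone}. We claim that, for some $c>0$ independent of $K$ and for all large $N$,
\begin{equation}\label{eq:mult}
c\,\mu_{KN}(A_k(N/4,KN))\,g(N)\ \le\ g(KN)\ \le\ \mu_{KN}(A_k(2N,KN))\,g(N).
\end{equation}

For the upper bound, condition on the heights outside $(-N,N)^2$. They determine $A_k(2N,KN)$. The conditional law inside dominates $\mu_N$, which corresponds to the minimal values outside. So $A_k(1,N)$ has conditional probability at most $g(N)$.

For the lower bound, let $O$ be the event that a circuit of vertices of height $1$ surrounds $[-N/2,N/2]^2$ within $(-N,N)^2$. In the representation of Lemma~\ref{lem:pasquier}, this annulus contains an open circuit with probability bounded below. The cluster of such a circuit has some even depth $2t$ in the tree. It has height $1$ with conditional probability $P_m^{2t}(1,1)$, which by reversibility is at least the stationary probability of $1$. Hence $\mu_{KN}(O)\ge c$. By positive association,
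\[
\mu_{KN}\big(O\cap A_k(N/4,KN)\big)\ge c\,\mu_{KN}(A_k(N/4,KN)).
\]

On $O$, let $\gamma$ be the outermost circuit. Its vertices have height $1$, and the faces touching it have height $2$. Thus $\gamma$ provides a connected set of low sites around the origin, on whichever sublattice is relevant for level $k$. On $O\cap A_k(N/4,KN)$, this set is joined to the boundary by a low path, and the existence of such a path is determined by the heights on and outside $\gamma$. Given these heights, the law inside $\gamma$ is $\mu_V$ for the set $V$ of enclosed vertices. This law is dominated by $\mu_N$. So, with conditional probability at least $g(N)$, a low path joins $[-1,1]^2$ to the low set along $\gamma$. This proves~\eqref{eq:mult}.

\smallskip\noindent\textbf{Step 3: conclusion.} Iterate~\eqref{eq:mult} along the powers of $K$, and use~\eqref{eq:annuli} and the monotonicity of $g$. We obtain
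\[
\frac{\log\big(c\,\PP[R<1/(4K)]\big)}{\log K}\le\liminf_{N\to\infty}\frac{\log g(N)}{\log N}\le\limsup_{N\to\infty}\frac{\log g(N)}{\log N}\le\frac{\log\PP[R\le4/K]}{\log K}.
\]
By~\eqref{eq:limsup}, both outer expressions have limit superior $-\alpha$ as $K\to\infty$. This proves~\eqref{eq:alpha}.
\end{proof}

\begin{thebibliography}{ADHLM26}

\bibitem[ABF84]{ABF} G.~E. Andrews, R.~J. Baxter and P.~J. Forrester. Eight-vertex SOS model and generalized Rogers--Ramanujan-type identities. \emph{J. Stat. Phys.} 35 (1984), 193--266.

\bibitem[ACSW24]{ACSW} M.~Ang, G.~Cai, X.~Sun and B.~Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.

\bibitem[ADHLM26]{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem[AOS98]{AOS98} I.~Affleck, M.~Oshikawa and H.~Saleur. Boundary critical phenomena in the three-state Potts model. \emph{J. Phys. A} 31 (1998), 5827.

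\bibitem[Bax80]{Bax80} R.~J. Baxter. Hard hexagons: exact solution. \emph{J. Phys. A} 13 (1980), L61--L70.

\bibitem[BH19]{BH19} S.~Benoist and C.~Hongler. The scaling limit of critical Ising interfaces is $\CLE_3$. \emph{Ann. Probab.} 47 (2019), 2049--2086.

\bibitem[Car07]{Cardy07} J.~Cardy. ADE and SLE. \emph{J. Phys. A} 40 (2007), 1427--1438.

\bibitem[CLWZ25]{CLWZ} G.~Cai, H.~Liu, B.~Wu and Z.~Zhuang. Three-point connectivity constant for $q$-state Potts spin clusters. arXiv:2510.05850.

\bibitem[DCM22]{DM22} H.~Duminil-Copin and I.~Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} 10 (2022), e23.

\bibitem[DCMT21]{DMT21} H.~Duminil-Copin, I.~Manolescu and V.~Tassion. Planar random-cluster model: fractal properties of the critical phase. \emph{Probab. Theory Related Fields} 181 (2021), 401--449.

\bibitem[DCST17]{DCST17} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349 (2017), 47--107.

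\bibitem[FQS84]{FQS} D.~Friedan, Z.~Qiu and S.~Shenker. Conformal invariance, unitarity, and critical exponents in two dimensions. \emph{Phys. Rev. Lett.} 52 (1984), 1575--1578.

\bibitem[GJ09]{GJ09} G.~Grimmett and S.~Janson. Random even graphs. \emph{Electron. J. Combin.} 16 (2009), R46.

\bibitem[Hus82]{Huse82} D.~A. Huse. Tricritical point of interacting hard squares: some exact results. \emph{Phys. Rev. Lett.} 49 (1982), 1121--1124.

\bibitem[Hus84]{Huse84} D.~A. Huse. Exact exponents for infinitely many new multicritical points. \emph{Phys. Rev. B} 30 (1984), 3908--3915.

\bibitem[KS16]{KS16} A.~Kemppainen and S.~Smirnov. Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE. arXiv:1609.08527.

\bibitem[KS19]{KS19} A.~Kemppainen and S.~Smirnov. Conformal invariance of boundary touching loops of FK Ising model. \emph{Comm. Math. Phys.} 369 (2019), 49--98.

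\bibitem[KSL25]{KSL} L.~K\"ohler-Schindler and M.~Lehmkuehler. The fuzzy Potts model in the plane: scaling limits and arm exponents. \emph{Probab. Theory Related Fields} 191 (2025), 287--359.

\bibitem[LSYZ26]{LSYZ} H.~Liu, X.~Sun, P.~Yu and Z.~Zhuang. The bulk one-arm exponent for the $\CLE_{\kappa'}$ percolations. \emph{Proc. Lond. Math. Soc.} 133 (2026), e70176. arXiv:2410.12724.

\bibitem[MSW17]{MSW17} J.~Miller, S.~Sheffield and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017), e4.

\bibitem[MSW21]{MSW21} J.~Miller, S.~Sheffield and W.~Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181 (2021), 669--710.

\bibitem[MSW22]{MSW22} J.~Miller, S.~Sheffield and W.~Werner. Simple conformal loop ensembles on Liouville quantum gravity. \emph{Ann. Probab.} 50 (2022), 905--949.

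\bibitem[Ope26]{OAI} OpenAI. Square-lattice FK interfaces and nested loops for $1\le q<4$. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pas87]{Pas87} V.~Pasquier. Two-dimensional critical systems labelled by Dynkin diagrams. \emph{Nuclear Phys. B} 285 (1987), 162--172.

\bibitem[Roc92]{Roche92} P.~Roche. On the construction of integrable dilute ADE models. \emph{Phys. Lett. B} 285 (1992), 49--53.

\bibitem[She09]{She09} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009), 79--129.

\bibitem[Smi10]{Smi10} S.~Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172 (2010), 1435--1467.

\bibitem[SSW09]{SSW09} O.~Schramm, S.~Sheffield and D.~B. Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288 (2009), 43--53.

\bibitem[SW12]{SW12} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176 (2012), 1827--1917.

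\bibitem[WNS92]{WNS92} S.~O. Warnaar, B.~Nienhuis and K.~A. Seaton. New construction of solvable lattice models including an Ising model in a field. \emph{Phys. Rev. Lett.} 69 (1992), 710--712.

\end{thebibliography}

\end{document}
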